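# A sharp quadratic large sieve, with applications to non-vanishing and small moments of modular L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the factor $(MN)^\varepsilon$ from the dyadic form of Heath-Brown's quadratic large sieve. We then show that, for every holomorphic newform with trivial character, a positive proportion of its quadratic twists have analytic rank exactly one. We find the order of magnitude of the $k$-th moment of the central derivative for $0<k\le 2$, and of the central value for $2-\sqrt2<k\le2$. It follows that $\gg X/(\log X)^{0.172}$ of the twists up to $X$ have non-zero central value. All results are unconditional.

## 1. Introduction

Let $f$ be a holomorphic newform of even weight $\kappa$, level $q$ and trivial character, with normalized Hecke eigenvalues $\lambda(n)$. Put $Q=24q$. Fix a sign $\iota$ and a reduced class $a\bmod Q$ with $a\equiv1\pmod 4$, and let
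$$\mathcal F=\{d\text{ squarefree}:\ \iota d>0,\ d\equiv a \bmod Q\},\qquad \mathcal F(X)=\{d\in\mathcal F:|d|\le X\}.$$
The root number $\varepsilon(f)\chi_d(-q)$ of $f\otimes\chi_d$ is constant on $\mathcal F$. Write it as $(-1)^r$ with $r\in\{0,1\}$. Changing $\iota$ changes $r$, so both values occur for every $f$. Put
$$L_d=L^{(r)}(\tfrac12,f\otimes\chi_d).$$

**Theorem A.** Let $X$ be large.

1. If $r=1$, then $L'(\frac12,f\otimes\chi_d)\ne0$ for $\gg X$ elements $d\in\mathcal F(X)$.
2. If $r=0$, then $L(\frac12,f\otimes\chi_d)\ne0$ for $\gg_\varepsilon X(\log X)^{-(3-2\sqrt2)-\varepsilon}$ elements $d\in\mathcal F(X)$. Here $3-2\sqrt2=0.1715\ldots$

When $\kappa=2$, part 1 and the theorems of Gross–Zagier and Kolyvagin–Logachev show that a positive proportion of the quadratic twists of the abelian variety $A_f$ have rank $\dim A_f$ and finite Tate–Shafarevich group.

**Theorem B.** For fixed $0<k\le2$ and large $X$,
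$$\sum_{d\in\mathcal F(X)}|L_d|^k\ll X(\log X)^{kr+k(k-1)/2}.$$
The matching lower bound holds for all such $k$ if $r=1$, and for $k>2-\sqrt2=0.5857\ldots$ if $r=0$.

**Theorem C.** For $M,N\ge1$ and all complex numbers $a_n$,
$$\sum_{M\le m<2M}\mu^2(m)\Big|\sum_{N\le n<2N}\mu^2(2n)\,a_n\Big(\frac mn\Big)\Big|^2\ll (M+N)\sum_n|a_n|^2,$$
with an absolute implied constant.

### Previous results

*Moments.* For central values, the sharp lower bound was known for $k\ge1$ [HS, GZ]. The sharp upper bound for $k\le1$ is due to Radziwiłł and Soundararajan [RS], who treat elliptic curves. The second moment is due to Li [Li]. Heap and Soundararajan [HS, §6] left open the lower bound for $k<1$, because their method needs a mollified second moment. Thakur [T] recently obtained lower bounds after an extra average along the critical line, and records the problem at the central point as open.

*Non-vanishing.* For general $f$, the best bounds I know are $X/\log X$. For central values this is due to Ono and Skinner [OS]. For derivatives it follows from the second moment in [KMSS], improving on $X^{1-\varepsilon}$ from [PP]. Under hypotheses on the mod 2 representation, one has $X/(\log X)^{1-\alpha(f)}$ for central values [O, KN]. Positive proportions were known under GRH, and for special forms through congruences (for example [KL]).

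For elliptic curves over $\mathbb Q$, Smith's theorem [Sm] and the 2-converse theorems announced in 2026 (see for example [C]) give more than Theorem A. In that case I claim novelty only for Theorem B.

*The large sieve.* Heath-Brown [HB] proved Theorem C, for initial segments, with an extra factor $(MN)^\varepsilon$. Li [Li] obtained an optimal bound when the coefficients are smoothed Hecke eigenvalues. See [dF, §1] for references to other refinements.

For $r=0$, I do not obtain a positive proportion of non-vanishing, nor the lower bound for $k\le2-\sqrt2$.

### The method

Theorem C follows from an exact orthogonality relation, (2.3) below, in which every term is a positive semidefinite kernel times a positive weight. No iteration is needed.

For Theorems A and B we do without the mollified second moment. In the approximate functional equation for $L_d$, the terms with $\log(X/n)\asymp J$ leave room for a mollifier of length $e^{cJ}$. We mollify each such piece as far as its own length allows. Its typical size is then about $J^{r-1/2}$. For $r=1$, the pieces that cannot be fully mollified are therefore negligible. For $r=0$, the same holds after we restrict to twists whose Euler product is somewhat large.

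The mollifiers follow the ideas of [RS, HS]. The Poisson summation follows [So, SY], and separating the terms near the critical length goes back to [SY].

## 2. Proof of Theorem C

In this section $n,n_1,n_2$ are positive, odd and squarefree, and lie in one fixed class modulo 4.

### 2.1. Positive kernels

For each prime $p$ define
$$\psi_{p,1}(n)=\Big(\frac pn\Big),\qquad \psi_{p,2}(n)=\frac{(p+1)1_{p\mid n}-1}{\sqrt{p+1}},\qquad \psi_{p,3}(n)=\sqrt p\;1_{p\mid n}\Big(\frac p{n/p}\Big).$$
Define $K_l(n_1,n_2)$ by
$$\sum_{l\ge1}\frac{K_l(n_1,n_2)}{l^s}=\prod_p\Big(1+\Big(1-\frac{p^{-2s}}{p+1}\Big)^{-1}\sum_{i=1}^3\frac{\psi_{p,i}(n_1)\psi_{p,i}(n_2)}{p^{is}}\Big),$$
where $i$ is a summation index. Each $K_l$ is a non-negative combination of kernels $\psi(n_1)\psi(n_2)$ with $\psi$ real, so it is positive semidefinite. For squarefree $l$ we have $K_l(n_1,n_2)=(\frac l{n_1})(\frac l{n_2})$.

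Put $g=(n_1,n_2)$ and $D=n_1n_2/g^2$. Since $D\equiv1\pmod4$, the character $\chi=(\frac{\cdot}{D})$ is even and primitive. With $x=p^{-s}$, direct calculation gives
$$1-\frac{x^2}{p+1}+\sum_{i=1}^3\psi_{p,i}(n_1)\psi_{p,i}(n_2)x^i=\begin{cases}1+\chi(p)x,&p\nmid n_1n_2,\\ 1-x^2,&p\mid D,\\ (1+\chi(p)x)(1-\chi(p)x+px^2),&p\mid g.\end{cases}$$
In particular $K_l(n_1,n_2)$ is bounded in $l$ for fixed $n_1,n_2$. With $\Pi(s)=\prod_p(1-p^{-2s}/(p+1))$, we obtain
$$\zeta(2s)\Pi(s)\sum_l\frac{K_l(n_1,n_2)}{l^s}=L(s,\chi)\prod_{p\mid g}\big(1-\chi(p)p^{-s}+p^{1-2s}\big).\tag{2.1}$$
The right side is Zagier's L-function of discriminant $n_1n_2$.

Let $\xi(s)$ be (2.1) multiplied by $(n_1n_2/\pi)^{s/2}\Gamma(s/2)$. Since $p^s-\chi(p)+p^{1-s}$ is invariant under $s\mapsto1-s$, we have $\xi(s)=\xi(1-s)$. Put $\delta=n_11_{n_1=n_2}$. The only possible poles of $\xi$ are simple poles at $1$ and $0$, with residues $\delta$ and $-\delta$.

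### 2.2. Positive weights

Let
$$Z(s)=(2s-1)\pi^{-s/2}\Gamma(s/2)\zeta(2s)\Pi(s).$$
The Euler product $\Pi(s)\zeta(1+2s)$ converges absolutely for $\Re s>-1/2$ and equals $\zeta(2)$ at $0$. Hence $Z$ is holomorphic on $\Re s\ge0$, with $Z(0)=2\zeta(2)$. Since $(2\sigma-1)\zeta(2\sigma)>0$ for $\sigma\ge0$, we have
$$Z(\sigma)>0\qquad(0\le\sigma\le1).$$

By Stirling's formula and the classical bounds for $1/\zeta$ and its derivatives on $\Re s\geq 1$, the function $Z$ is Schwartz on each line $\Re s=\sigma\ge0$. Therefore
$$z(u)=\frac1{2\pi i}\int_{(\sigma)}Z(s)e^{-su}\,ds$$
is real and independent of $\sigma\geq 0$. For each such $\sigma$, the function $z(u)e^{\sigma u}$ is Schwartz and has integral $Z(\sigma)$.

For $A\ge1$ put
$$w_0(u)=(1+e^{u/A})^{-A}(1+u^2/A^2)^{-1}.$$
This function is integrable, and $w_0(-u)=e^uw_0(u)$. With $\sigma(u)=e^{u/A}/(1+e^{u/A})\in(0,1)$, we have
$$\frac{w_0(u-v)}{w_0(u)}=\exp\Big(v\sigma(u)+O\Big(\frac{|v|+v^2}A\Big)\Big),\qquad \frac{w_0(u-v)}{w_0(u)}\le2(1+v^2)(1+e^v).$$
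By dominated convergence, $(z*w_0)(u)/w_0(u)=Z(\sigma(u))+o(1)$ as $A\to\infty$, uniformly in $u$. Fix an absolute $A$ so large that $z*w_0$ is positive and $\asymp w_0$.

For real $b$ put
$$w(u)=w_0(u-b)+e^bw_0(u+b),\qquad \Psi=z*w.$$
Then $w(-u)=e^uw(u)$ and, uniformly in $b$,
$$\Psi\asymp w,\qquad |\Psi^{(j)}|\le|z^{(j)}|*w\ll_jw,\qquad \int w\asymp1+e^b.\tag{2.2}$$

### 2.3. The orthogonality relation

By (2.1),
$$\Theta(v):=\frac1{2\pi i}\int_{(2)}(2s-1)\xi(s)e^{sv}\,ds=\sum_lK_l(n_1,n_2)\,z\Big(\log\frac l{\sqrt{n_1n_2}}-v\Big).$$
Moving the contour to $\Re s=-1$ and using the functional equation gives
$$\Theta(v)+e^v\Theta(-v)=\delta(1+e^v).$$
Integrate this against $w(v)$, and use $e^vw(v)=w(-v)$. The result is
$$\sum_{l\ge1}K_l(n_1,n_2)\,\Psi\Big(\log\frac l{\sqrt{n_1n_2}}\Big)=n_11_{n_1=n_2}\int w.\tag{2.3}$$
The interchange is justified by (2.2), since $w(u)\ll_b e^{-u}u^{-2}$ as $u\to\infty$.

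### 2.4. Separating the variables

Let $\eta\in(0,1)$ be a small absolute constant. By Cauchy–Schwarz, it suffices to treat sequences $a$ supported on one class modulo 4 in $[N,Ne^\eta]$. Take $b=\log(M/N)$ and $u_l=\log(l/N)$. Put
$$\mathcal Q_l(a,a')=\sum_{n_1,n_2}K_l(n_1,n_2)a_{n_1}\overline{a'_{n_2}},\qquad \Delta=\sup_{\|a\|=1}\sum_lw(u_l)\mathcal Q_l(a,a),$$
where the supremum is over such sequences. It is finite.

Multiply $x\mapsto\Psi(u_l-x)$ by a fixed smooth cutoff equal to 1 on $[-1,1]$, and apply Fourier inversion. By (2.2),
$$\Psi(u_l-x)=\int c_l(t)e^{itx}\,dt\quad(|x|\le1),\qquad c_l(t)\ll w(u_l)(1+|t|)^{-3}.$$
Write $a^t_n=a_n(n/N)^{it/2}$. Then (2.3) gives
$$\sum_l\int c_l(t)\mathcal Q_l(a^t,a^{-t})\,dt=\Big(\int w\Big)\sum_nn|a_n|^2\ll(M+N)\|a\|^2.$$
Now
$$\mathcal Q_l(a^t,a^{-t})-\mathcal Q_l(a,a)=\mathcal Q_l(a^t-a,a^{-t})+\mathcal Q_l(a,a^{-t}-a),$$
and $\|a^{\pm t}-a\|\le\eta|t|\,\|a\|$. Since each $\mathcal Q_l$ is positive semidefinite, Cauchy–Schwarz gives
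$$\sum_lw(u_l)\big|\mathcal Q_l(a^t,a^{-t})-\mathcal Q_l(a,a)\big|\le2\eta|t|\Delta\|a\|^2.$$
Hence
$$\sum_l\Psi(u_l)\mathcal Q_l(a,a)\ll(M+N+\eta\Delta)\|a\|^2.$$
Since $\Psi\gg w$, we get $\Delta\ll M+N+\eta\Delta$, and so $\Delta\ll M+N$ if $\eta$ is small enough. Finally, $w(u_l)\gg1$ for $M\le l<2M$. Keeping only the squarefree $l$ in this range proves Theorem C. ∎

## 3. Mean values

From now on $\mathcal L=\log X$. Constants, including $C$, may depend on $f$ and on fixed test functions, and $C$ may change from line to line. We use the following standard facts:

* $|\lambda(n)|\le\tau(n)$ and $\sum_{n\le x}\lambda(n)^2\ll x$.
* $\sum_{p\le x}\lambda(p)^2/p=\log\log x+O(1)$.
* $L(s,\mathrm{sym}^2f)$ is holomorphic and of polynomial growth on $\Re s\ge3/4$, and is positive at $1$.
* $L(\frac12,f\otimes\chi_d)\ge0$ (Waldspurger; see [G]).

**We redefine $\lambda(n)$ to be $0$ when $(n,Q)>1$.** For $m\ne0$ and a character $\omega\bmod Q$, put
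$$D_{m,\omega}(s)=\sum_n\lambda(n)\omega(n)\Big(\frac mn\Big)n^{-1/2-s}.$$
This is entire. We omit $\omega$ when it is principal.

Fix a non-negative $\Phi\in C_c^\infty(1,2)$ of integral 1, and put
$$\langle F\rangle=\frac1{c_0X}\sum_{d\in\mathcal F}F(d)\Phi(|d|/X),\qquad c_0=\frac1Q\prod_{p\nmid Q}(1-p^{-2}).$$
Fix also a smooth $\phi\ge0$, supported in $[1/2,2]$, with $\sum_{J\in2^{\mathbb Z}}\phi(u/J)=1$ for $u>0$.

**Lemma 1.** For $K\ge1$ and $0\le\Re s\le1$,
$$\sum_{0<|m|\le K}\mu^2(|m|)\,|D_{m,\omega}(s)|^2\ll K(\log2K)^C(2+|s|)^C.$$

*Proof.* By Phragmén–Lindelöf, applied to $\sum_m c_mD_{m,\omega}(s)$ with $\|c\|=1$, we may assume $s=it$. Up to bounded Euler factors at $p\mid Q$, the value $D_{m,\omega}(it)$ equals $L(\frac12+it,g_m)$ for a newform $g_m$ of weight $\kappa$ and level $O(m^2)$.

Put $Y=2K(2+|t|)$. The approximate functional equation [IK, Theorem 5.3] bounds this value by
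$$\sum_{N=1,2,4,\dots}\int_{(\alpha_N)}Y^{\alpha_N}\Big|\sum_{N\le n<2N}\frac{\lambda_{g_m}(n)}{n^{1/2+it+w}}\Big|\,\frac{e^{-|w|}\,|dw|}{|w|},$$
where $\alpha_N=1/\log Y$ for $N\le Y$, and $\alpha_N=2$ otherwise.

Write $n=n_0n_1^2n_2$, with $n_0\mid Q^\infty$, $(n_1n_2,Q)=1$ and $n_2$ squarefree. Apply Minkowski's inequality in $n_0,n_1,w$, and apply Theorem C in $n_2$ to each dyadic range of $m$. The term $N$ then has $\ell^2(m)$-norm
$$\ll\min(1,Y/N)^2(K+N)^{1/2}(\log YN)^C.$$
Summing over $N$ proves the lemma. ∎

The next lemma needs the full strength of Theorem C.

**Lemma 2.** Let $V_d$ be smooth functions supported in $[1/2,2]$, with each derivative bounded uniformly in $d$. For $N\ge1$,
$$\Big\langle\Big|\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}V_d(n/N)\Big|^2\Big\rangle\ll(1+N/X)(\log\mathcal L)^C.$$

*Proof.* Write $D_d(s)=H_d(s)\sum_n\mu^2(n)\lambda(n)\chi_d(n)n^{-1/2-s}$. With $x=p^{-1/2-s}$,
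$$H_d(s)=\prod_{p\nmid dQ}\big(1-\lambda(p^2)x^2+\lambda(p)\chi_d(p)x^3\big)^{-1}.$$
The polynomial here equals $(1+\lambda(p)\chi_d(p)x)(1-\lambda(p)\chi_d(p)x+x^2)$. It has no zero for $\Re s\ge-1/20$, because $p\ge5$. In that half-plane $H_d$ is therefore holomorphic, and
$$H_d(s)\ll|L(1+2s,\mathrm{sym}^2f)|\prod_{p\mid d}(1+C|x|^2).$$
Put $\eta=1/\log\mathcal L$. Separating the primes $p\le\mathcal L$ from the others, we find $H_d(s)\ll(2+|s|)^C(\log\mathcal L)^C$ on $\Re s=-\eta$.

Let $R_M(s)$ be the part of the squarefree series with $M\le n<2M$. By Mellin inversion, the sum in the lemma equals
$$\sum_{\substack{M=1,2,4,\dots\\ M\le2N}}\frac1{2\pi i}\int_{(-\eta)}\widetilde V_d(s)N^sH_d(s)R_M(s)\,ds.$$
Theorem C gives $\langle|R_M(s)|^2\rangle\ll(1+N/X)M^{2\eta}$. Now use Minkowski's inequality and $\sum_M(M/N)^\eta\ll1/\eta$. ∎

For $p\nmid Q$, let $\mathbf X(p)$ be independent random variables, equal to $0$ with probability $1/(p+1)$ and otherwise uniform on $\{\pm1\}$. Extend $\mathbf X$ completely multiplicatively. Boldface will indicate that $\chi_d$ has been replaced by $\mathbf X$.

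**Lemma 3.** Let $W$ be smooth and supported in $[1,2]\times[1/2,2]^2$, with each derivative bounded. Let $N_1,N_2\ge1$ with $N_1N_2\le X^2$, and let $\ell\le X$ be coprime to $Q$. Then
$$\begin{aligned}&\frac1{c_0X}\sum_{d\in\mathcal F}\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{\sqrt{n_1n_2}}\chi_d(n_1n_2\ell)\,W\Big(\frac{|d|}X,\frac{n_1}{N_1},\frac{n_2}{N_2}\Big)\\ &\quad=\sum_{n_1,n_2}\frac{\lambda(n_1)\lambda(n_2)}{\sqrt{n_1n_2}}\,\mathbb E\mathbf X(n_1n_2\ell)\int W\Big(x,\frac{n_1}{N_1},\frac{n_2}{N_2}\Big)dx+O\Big(\mathcal L^C\ell^2\Big(\frac{N_1N_2}{X^2}\Big)^{1/8}\Big).\end{aligned}$$

*Proof.* Put $\theta=\sqrt{N_1N_2}/X$, $Y=\theta^{-1/2}$ and $n=n_1n_2\ell$. Detect squarefree $d$ by $\sum_{b^2\mid d}\mu(b)$.

*The terms $b>Y$.* Write $d=mb_1^2$ with $m$ squarefree, so that $b\mid b_1$. We have $D_d(it)\ll b_1^\varepsilon|D_m(it)|$. Use Mellin inversion in $n_1,n_2$ on the imaginary axes, followed by Cauchy–Schwarz and Lemma 1. These terms contribute
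$$\ll\mathcal L^C\sum_{b_1>Y}b_1^{-2+\varepsilon}\ll\mathcal L^CY^{-1/2}.$$

*The terms $b\le Y$.* Write $d=b^2m$. We may assume $(b,Qn)=1$, and $m$ lies in a class $c\bmod Q$. Poisson summation gives
$$\sum_{m\equiv c\,(Q)}\Big(\frac mn\Big)F(m)=\frac1{Qn}\sum_{h\in\mathbb Z}\widehat F\Big(\frac h{Qn}\Big)\,e\Big(\frac{hc\bar n}Q\Big)\Big(\frac Qn\Big)\epsilon_n\,\mathfrak g_h(n).$$
Here $\epsilon_n$ is $1$ or $i$ according as $n\equiv1$ or $3\pmod4$, and $\mathfrak g_h(n)=\epsilon_n^{-1}\sum_{x\bmod n}(\frac xn)e(hx/n)$. By [So, Lemma 2.3], $\mathfrak g_h$ is multiplicative, and for $p^\alpha\Vert h$,
$$\mathfrak g_h(p^\beta)=\begin{cases}\varphi(p^\beta),&\beta\le\alpha\text{ even},\\ -p^\alpha,&\beta=\alpha+1\text{ even},\\ \big(\frac{hp^{-\alpha}}p\big)p^{\alpha+1/2},&\beta=\alpha+1\text{ odd},\\0,&\text{otherwise}.\end{cases}$$

The term $h=0$ is supported on square $n$. Completing its sum over $b$ costs $O(\mathcal L^C/Y)$. This gives the main term, because
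$$\frac{\varphi(n)}{Qn}\prod_{p\nmid Qn}(1-p^{-2})=c_0\prod_{p\mid n}\frac p{p+1}.$$

For $h\ne0$, write $h=h_0h_1^2$ with $h_0$ squarefree, and put $H=b^2\ell N_1N_2/X$. Expand $e(hc\bar n/Q)(\frac Qn)\epsilon_n$ in characters $\omega\bmod Q$. The factor $\widehat F$ is $X/b^2$ times a smooth function of $n_1/N_1$ and $n_2/N_2$, all of whose derivatives are $\ll(1+|h|/H)^{-2}$. Mellin inversion leads to the series
$$\mathcal Z(s_1,s_2)=\sum_{(n_1n_2,b)=1}\frac{\lambda(n_1)\lambda(n_2)\omega(n_1n_2)}{n_1^{s_1}n_2^{s_2}}\frac{\mathfrak g_h(n)}n.$$

Suppose $\Re s_1,\Re s_2\ge1/\mathcal L$. If $p\nmid b\ell h_1$, the Euler factor of $\mathcal Z$ is that of $D_{h_0,\omega}(s_1)D_{h_0,\omega}(s_2)$ times $1+O(p^{-1-2/\mathcal L})$. At the other primes the ratio is $O((\alpha+2)^4)$, where $p^\alpha\Vert h$. Thus $\mathcal Z$ continues holomorphically to this region, where
$$\mathcal Z(s_1,s_2)\ll\mathcal L^C(b\ell h_1)^\varepsilon|D_{h_0,\omega}(s_1)D_{h_0,\omega}(s_2)|.$$
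Move both contours to real part $1/\mathcal L$, and apply Lemma 1 to dyadic ranges of $h_0$. The terms $h\neq0$ contribute
$$\ll\mathcal L^C\sum_{b\le Y}\frac{(b\ell)^\varepsilon}{b^2\sqrt{N_1N_2}}\sum_{h_1\ge1}\frac{H}{h_1^{2-\varepsilon}}\ll\mathcal L^C\ell^2Y^{3/2}\theta.$$
Since $Y^{3/2}\theta=Y^{-1/2}=\theta^{1/4}$, the lemma follows. ∎

## 4. The mollifiers

Fix $0\le k\le2$. Define $y_j$ by
$$\log y_j=e^{-j^4}\mathcal L.$$
Let $j_0$ be a large constant, and let $j_*$ be the largest integer with $(j_*+1)^4\le\log\mathcal L$. For $j_0\le j<j_*$, let $I_j$ be the set of primes in $(y_{j+1},y_j]$. Let $I_{j_*}$ be the set of all primes $p\le y_{j_*}$ with $p\nmid Q$. Put
$$P_j=\sum_{p\in I_j}\frac{\lambda(p)\chi_d(p)}{\sqrt p},\qquad v_j=\sum_{p\in I_j}\frac{\lambda(p)^2}p.$$
Then
$$v_j\asymp\sum_{p\in I_j}\frac1p\asymp j^3,\qquad \sum_{j\le i\le j_*}v_i=\log\log y_j+O(1).$$

Products over blocks are always restricted to indices in $[j_0,j_*]$. In estimates for a single block we write $v=v_j$, and the constants there do not depend on $j_0$. Other constants may depend on $j_0$ and $k$.

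By independence and symmetry, for real $\beta$ and integers $n\geq1$,
$$\mathbb Ee^{\beta\mathbf P_j}\le e^{\beta^2v/2},\qquad \mathbb E|\mathbf P_j|^n\le(Cnv)^{n/2}.\tag{4.1}$$

To localize $P_j$ near $kv$, we use the entire function
$$h_j(x)=\Big(1-\sin^4\frac{x-kv}{2v}\Big)^{\lceil v^{3/2}\rceil}.$$
For real $x$,
$$0\le h_j(x)\le1,\qquad 1-h_j(x)\ll(x-kv)^4v^{-5/2}.\tag{4.2}$$

**Lemma 4.** As $j\to\infty$, uniformly in $X$,
$$\mathbb E\big[e^{2(k-1)\mathbf P_j}h_j(\mathbf P_j)^2\big]\le\exp\big((\tfrac32k^2-2k+o(1))v\big).$$

*Proof.* Fix a small $\varepsilon>0$, and split according to the value $x$ of $\mathbf P_j$.

* If $x\ge(k-\varepsilon)v$, then $e^{2(k-1)x}\le e^{kx}e^{(k-2)(k-\varepsilon)v}$. By (4.1), the contribution is at most $\exp((\frac32k^2-2k+2\varepsilon)v)$.
* If $(k-5)v\le x<(k-\varepsilon)v$, the integrand is at most $\exp(Cv-c_\varepsilon v^{3/2})$ with $c_\varepsilon>0$.
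* If $x<(k-5)v$, then $e^{2(k-1)x}\le e^{(k-5)x}e^{(k+3)(k-5)v}$. The contribution is at most $\exp((\frac32k^2-7k-\frac52)v)$. ∎

Say that a real polynomial $g$ *represents* a function $F$ at level $j$ if
$$\deg g\le v^4,\qquad |\text{coefficients of }g|\le e^{v^2},\qquad \|g(\mathbf P_j)-F(\mathbf P_j)\|_2\le e^{-v^2}.$$
Let $[F]_j$ be the Taylor polynomial of $F$ at $0$ of degree $\lfloor v^3\rfloor$.

**Lemma 5.** Let $F(x)$ be $e^{\beta x}$ or $e^{\beta x}h_j(x)$, with $|\beta|\le1$.

1. If $|x|\le v^2$, then $|[F]_j(x)-F(x)|\le e^{-v^3}$.
2. A product of at most six factors, each equal to $x$ or to some $[F]_j$, represents the corresponding product of functions.
3. For $|\beta|\le2$, the non-negative polynomial $u_{j,\beta}(x)=[e^{\beta x/2}]_j^2+(x/v^2)^{2\lceil v^2\rceil}$ represents $e^{\beta x}$.

*Proof.* Put $m=\lceil v^{3/2}\rceil$. On $\mathbb C$ we have $|F(z)|\le2^me^{3\sqrt v|z|}$. By Cauchy's estimate, the $n$-th Taylor coefficient is at most $2^m(9\sqrt v/n)^n$. This gives part 1. By (4.1), it also gives
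$$\|([F]_j-F)(\mathbf P_j)\|_{12}\le2^m\sum_{n>v^3}(Cv/\sqrt n)^n\le e^{-v^3}.$$
All the coefficients are at most $e^{O(v^{3/2})}$, and $\|F(\mathbf P_j)\|_{12}\le e^{6v}$. Part 2 follows from Hölder's inequality, with error $e^{-v^3+O(v)}$. In part 3, the added term has $L^2$ norm at most $(C/v)^{v^2}$, by (4.1). ∎

Suppose that $g_i$ represents some function at level $i$ for each $i\ge j$. Expand
$$G=\prod_{i\ge j}g_i(P_i)=\sum_\ell c_\ell\chi_d(\ell).$$
The length of this sum and the quantity $\sum|c_\ell|\ell^2$ are both at most $\exp(C\sum_{i\ge j}i^{12}\log y_i)$. For large $j_0$ we therefore have
$$c_\ell=0\ \text{ for }\ell>y_{j-1}^{1/100},\qquad \sum_\ell|c_\ell|\ell^2\le y_{j-1}^{1/100}.\tag{4.3}$$
Lemma 3, with $N_1=N_2=1$ and $W=\Phi\otimes\phi\otimes\phi$, now gives
$$\langle G\rangle=\prod_{i\ge j}\mathbb Eg_i(\mathbf P_i)+O(X^{-1/5}).\tag{4.4}$$

The random Euler factors are
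$$\mathbf D_p(s)=\Big(1-\frac{\lambda(p)\mathbf X(p)}{p^{1/2+s}}+\frac{\mathbf X(p)^2}{p^{1+2s}}\Big)^{-1}=1+\frac{\lambda(p)\mathbf X(p)}{p^{1/2+s}}+\frac{\lambda(p^2)\mathbf X(p)^2}{p^{1+2s}}+O(p^{-3/2}).\tag{4.5}$$
The expansion holds for $\Re s\ge0$. If $p\in I_j$, it also holds for $\Re s\ge-1/\log y_j$. Put $\mathbf D=\prod_{p\nmid Q}\mathbf D_p$ and $\mathbf D_{(j)}=\prod_{p\in I_j}\mathbf D_p$. Since $\mathbb E|\mathbf D_p(s)|^4=1+O(1/p)$,
$$\|\mathbf D_{(j)}(s)\|_4\le e^{Cv}\qquad(\Re s\ge-1/\log y_j).\tag{4.6}$$

## 5. Two mollified estimates

Let $\gamma(s)$ be the product of $(\sqrt q/2\pi)^s\,\Gamma(\kappa/2+s)/\Gamma(\kappa/2)$ and the Euler factors of $L(\frac12+s,f\otimes\chi_d)$ at $p\mid Q$. It does not depend on $d\in\mathcal F$, it is holomorphic for $\Re s>-1/2$, and $\gamma(0)>0$. The functional equation gives
$$L_d=\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}V(n/|d|),\qquad V(x)=\frac2{2\pi i}\int_{(1)}\gamma(s)x^{-s}\frac{ds}{s^{r+1}}.\tag{5.1}$$
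The function $V$ decays rapidly at infinity. For bounded $x$,
$$V(x)=c_1\log(1/x)+c_2+O(x^{1/4}),\tag{5.2}$$
where $c_1=0$ if $r=0$. Both estimates may be differentiated by $x\,d/dx$ any number of times.

**Proposition 6.** Suppose that each $g_j$ represents $e^{(k-1)x}$ or $e^{(k-1)x}h_j(x)$ at level $j$. Let $G=\prod_{j\ge j_0}g_j(P_j)$. Then $\langle L_dG\rangle$ is positive, and
$$\langle L_dG\rangle\asymp\mathcal M:=\mathcal L^{r+(k^2-1)/2}.$$

*Proof.* The terms $n>X^{3/2}$ in (5.1) are negligible. Split the others with $\phi$, and apply Lemma 3 with $N_2=1$, together with (4.3). Up to a negative power of $X$, we obtain
$$\langle L_dG\rangle=\int\Phi(x)\,\frac2{2\pi i}\int_{(1)}\gamma(s)(xX)^s\,\mathbb E[\mathbf D(s)\mathbf G]\,\frac{ds}{s^{r+1}}\,dx.$$
For $\Re s\ge-1/8$, the continuation of $\mathbb E[\mathbf D(s)\mathbf X(\ell)]$ is $L(1+2s,\mathrm{sym}^2f)$ times a holomorphic Euler product of size $O(\ell)$. Move the contour to $\Re s=-1/8$. By (4.3), only the residue at $0$ matters.

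By independence,
$$\mathbb E[\mathbf D(s)\mathbf G]=Y(s)\prod_jm_j(s),\qquad m_j(s)=\frac{\mathbb E[\mathbf D_{(j)}(s)g_j(\mathbf P_j)]}{\mathbb E\mathbf D_{(j)}(s)}.$$
Here $Y(s)$ is the continuation of $\mathbb E\mathbf D(s)$. It does not depend on $X$, and $Y(0)>0$.

We first evaluate $m_j(0)$. By (4.5),
$$\frac{\mathbb E[\mathbf D_{(j)}(0)e^{(k-1)\mathbf P_j}]}{\mathbb E\mathbf D_{(j)}(0)}=\exp\Big(\frac{k^2-1}2v+O\Big(\sum_{p\in I_j}p^{-3/2}\Big)\Big).$$
Tilt the probability measure by the positive weight $\mathbf D_{(j)}(0)e^{(k-1)\mathbf P_j}$. The variables $\mathbf X(p)$, $p\in I_j$, remain independent, and their means become $k\lambda(p)/\sqrt p+O(1/p)$. So $\mathbf P_j$ has mean $kv+O(1)$ and fourth central moment $O(v^2)$. By (4.2), the tilted mean of $h_j(\mathbf P_j)$ is $1+O(v^{-1/2})$.

Replacing the function by $g_j$ costs $e^{-v^2+Cv}$, by (4.6). Thus
$$m_j(0)=\exp\Big(\frac{k^2-1}2v_j+O\Big(j^{-3/2}+\sum_{p\in I_j}p^{-3/2}\Big)\Big),\qquad\text{so}\quad \prod_jm_j(0)\asymp\mathcal L^{(k^2-1)/2}.$$

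The numerator and denominator of $m_j$ are at most $e^{Cv}$ in absolute value on $|s|\le1/\log y_j$. Both are at least $e^{-Cv}$ at $s=0$. By the Schwarz lemma,
$$m_j(s)=m_j(0)\big(1+O(e^{Cj^3-j^4})\big)\qquad(|s|\le1/\mathcal L).$$
Compute the residue as an integral over $|s|=1/\mathcal L$. It equals
$$2\gamma(0)Y(0)\,\mathcal L^r\,\big(1+O(e^{-j_0})+O(1/\mathcal L)\big)\prod_jm_j(0),$$
with implied constants independent of $j_0$. Taking $j_0$ large proves the proposition. ∎

We now fix $j_0$. The next result takes the place of the mollified second moment.

**Proposition 7.** There is a decomposition $L_d=\sum_{j=j_0}^{j_*+1}T_j$ into real functions of $d$ with the following property. If, for each $i\geq j$, the polynomial $g_i$ is non-negative and represents $e^{(k-2)x}$ at level $i$, then
$$\Big\langle T_j^2\prod_{i\ge j}g_i(P_i)\Big\rangle\ll e^{Cj^3}(\log y_j)^{2r-1+k^2/2}.\tag{5.3}$$
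For $j=j_*+1$ the product is empty.

*Proof.* Put $J_*=\log y_{j_*-1}$. Then $e^{j_*^3}\le J_*\le e^{Cj_*^3}$, and $j_*^4\asymp\log\mathcal L$. For powers of two $J\ge J_*$, put
$$S_J=\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}\Big(c_1\log\frac{|d|}n+c_2\Big)\phi\Big(\frac{\log(X/n)}J\Big).$$
This vanishes for $J>2\mathcal L$. Define:

* $T_{j_0}$ as the sum of the $S_J$ with $J\ge\log y_{j_0-1}$;
* $T_j$, for $j_0<j\le j_*$, as the sum of those with $\log y_{j-1}\le J<\log y_{j-2}$;
* $T_{j_*+1}=L_d-\sum_JS_J$.

*The last piece.* By (5.1) and (5.2), $T_{j_*+1}$ is a sum of $\lambda(n)\chi_d(n)/\sqrt n$ against a smooth weight. This weight and its derivatives with respect to $\log n$ are
$$\ll\begin{cases}(n/X)^{1/4},& n\le Xe^{-2J_*},\\ J_*,& Xe^{-2J_*}<n\le X,\\ (n/X)^{-2},& n>X.\end{cases}$$
Lemma 2 and Minkowski's inequality give $\langle T_{j_*+1}^2\rangle\ll J_*^4(\log\mathcal L)^C\ll e^{Cj_*^3}$. Since $1\le\log y_{j_*+1}\le e^{Cj_*^3}$, this is (5.3).

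*The other pieces.* Let $j\le j_*$ and $G=\prod_{i\ge j}g_i(P_i)$. We have $|S_J|\ll J^r(|U_{\phi(u)}|+|U_{u\phi(u)}|)$, where
$$U_\rho=\sum_n\frac{\lambda(n)\chi_d(n)}{\sqrt n}\,\rho\Big(\frac{\log(X/n)}J\Big).$$
The sum $T_j$ contains $O(j^3)$ values of $J$. Each satisfies $\log y_{j-1}\le J\ll e^{Cj^3}\log y_j$. As $G\ge0$, it suffices to show that
$$\langle U_\rho^2G\rangle\ll J\log(4\mathcal L/J)\,(\log y_j)^{k^2/2-2}.\tag{5.4}$$

Split both copies of $U_\rho$ with $\phi$. Only $N_1,N_2\le2Xe^{-J/2}$ occur. Lemma 3 and (4.3) give
$$\langle U_\rho^2G\rangle=\mathbb E[\mathbf U_\rho^2\mathbf G]+O(\mathcal L^Ce^{J/100-J/8}).$$
Since $J\ge J_*$, the error is smaller than any power of $1/\mathcal L$. With $\widehat\rho(s)=\int\rho(u)e^{-us}du$,
$$\mathbb E[\mathbf U_\rho^2\mathbf G]=\frac{J^2}{(2\pi i)^2}\int_{(1)}\int_{(1)}\widehat\rho(Js_1)\widehat\rho(Js_2)X^{s_1+s_2}\,\mathbb E[\mathbf D(s_1)\mathbf D(s_2)\mathbf G]\,ds_1ds_2.\tag{5.5}$$
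The expectation factors over the blocks $i\ge j$ and the primes $p>y_j$. The resulting product converges absolutely for $\Re s_1,\Re s_2>0$. Move both contours to real part $1/\mathcal L$.

Put $\beta_p=(k-2)1_{p\le y_j}$. By (4.5),
$$\mathbb E\big[\mathbf D_p(s_1)\mathbf D_p(s_2)e^{\beta_p\lambda(p)\mathbf X(p)/\sqrt p}\big]=1+\theta_p+O(p^{-3/2}),$$
where
$$\theta_p=\frac{\lambda(p)^2}{p^{1+s_1+s_2}}+\frac{\lambda(p^2)}{p^{1+2s_1}}+\frac{\lambda(p^2)}{p^{1+2s_2}}+\frac{\lambda(p)^2}p\Big(\beta_p(p^{-s_1}+p^{-s_2})+\frac{\beta_p^2}2\Big).$$
In block $i$, replacing $e^{(k-2)x}$ by $g_i$ costs $e^{-v_i^2+Cv_i}$, by (4.6). Also $\sum_{p\in I_i}|\theta_p|\ll v_i$. Hence the expectation in (5.5) is $\ll\exp(\Re\sum_p\theta_p)$.

The first three terms of $\theta_p$ contribute a factor
$$\begin{aligned}&\ll|\zeta(1+s_1+s_2)L(1+s_1+s_2,\mathrm{sym}^2f)L(1+2s_1,\mathrm{sym}^2f)L(1+2s_2,\mathrm{sym}^2f)|\\ &\ll\frac{(2+|s_1|+|s_2|)^C}{|s_1+s_2|}.\end{aligned}$$
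For the last term use $\sum_{p\le y}|p^{-s}-1|/p\ll\log(2+|s|\log y)$, valid for $\Re s\ge0$. Since $2(k-2)+(k-2)^2/2=k^2/2-2$, this term contributes a factor
$$\ll(\log y_j)^{k^2/2-2}\big(2+(|s_1|+|s_2|)\log y_j\big)^C.$$

Now $\log y_j\le J\le2\mathcal L$, and $\widehat\rho$ decays rapidly on vertical lines. So (5.5) is
$$\ll(\log y_j)^{k^2/2-2}J^2\iint\frac{(1+J|t_1|)^{-2}(1+J|t_2|)^{-2}}{1/\mathcal L+|t_1+t_2|}\,dt_1dt_2,$$
which gives (5.4). ∎

## 6. Proofs of Theorems A and B

It suffices to prove the corresponding statements for $\langle\cdot\rangle$. For lower bounds we then replace $X$ by $X/2$. For upper bounds we sum over a sufficiently fine geometric progression of scales.

### 6.1. Upper bounds

Put $\mathcal U_{j,\beta}=\prod_{i\ge j}u_{i,\beta}(P_i)$. By Lemma 5, $u_{i,\beta}(x)\ge(1-e^{-v_i})e^{\beta x}$ when $|x|\le v_i^2$. Otherwise $u_{i,\beta}(x)\ge1$. Therefore, pointwise,
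$$\mathcal U_{j,\beta}^{\,\theta}\;\mathcal U_{j,\beta'}^{\,1-\theta}\gg1\qquad\text{if }0\le\theta\le1\text{ and }\theta\beta+(1-\theta)\beta'=0.$$

Take $\theta=k/2$, $\beta=k-2$ and $\beta'=k$. Hölder's inequality, (5.3), (4.4) and (4.1) give
$$\langle|T_j|^k\rangle\ll\langle T_j^2\,\mathcal U_{j,k-2}\rangle^{k/2}\langle\mathcal U_{j,k}\rangle^{1-k/2}\ll e^{Cj^3}\big(e^{-j^4}\mathcal L\big)^{kr+k(k-1)/2}.$$
If $r=1$ and $k>0$, or if $k>1$, the exponent is positive. We may then sum over $j$, using subadditivity for $k\le1$ and Minkowski's inequality for $k\ge1$.

If $r=0$ and $k\le1$, we argue as in [RS]. Since $L_d\ge0$, Proposition 6 gives
$$\langle L_d^k\rangle\ll\langle L_d\,\mathcal U_{j_0,k-1}\rangle^k\langle\mathcal U_{j_0,k}\rangle^{1-k}\ll\mathcal L^{k(k^2-1)/2+(1-k)k^2/2}=\mathcal L^{k(k-1)/2}.$$
This proves the upper bound in Theorem B.

### 6.2. The mollified first moment is not carried by a small set

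Assume that
$$\delta_k:=2r-1+2k-\frac{k^2}2>0.$$
This holds for all $0\le k\le2$ if $r=1$, and for $2-\sqrt2<k\le2$ if $r=0$. Put
$$a_j=[e^{(k/2-1)x}]_j(P_j),\qquad b_j=[e^{kx/2}h_j(x)]_j(P_j),\qquad A=\prod_ja_j,\qquad B=\prod_jb_j.$$
Define a measure on $\mathcal F$ by
$$\nu(\mathcal E)=\mathcal L^{-k^2/2}\langle B^21_{\mathcal E}\rangle.$$
By Lemma 5, (4.4) and (4.1), its total mass is $O(1)$. By Proposition 6,
$$\langle L_dAB\rangle\gg\mathcal M.\tag{6.1}$$

Cauchy–Schwarz gives
$$\langle|T_jAB|\rangle^2\le\Big\langle T_j^2\prod_{i\ge j}a_i^2\Big\rangle\Big\langle\prod_{i\ge j}b_i^2\prod_{i<j}a_i^2b_i^2\Big\rangle.$$
Bound the first factor by (5.3). For the second, use (4.4), then (4.1) when $i\ge j$ and Lemma 4 when $i<j$. Since $\sum_{i<j}v_i=j^4+O(j^3)$, we obtain
$$\langle|T_jAB|\rangle^2\ll\big(e^{-j^4}\mathcal L\big)^{2r-1+k^2}e^{(\frac32k^2-2k+o(1))j^4}=\mathcal M^2e^{-(\delta_k+o(1))j^4}.\tag{6.2}$$
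Here $o(1)\to0$ as $j\to\infty$, uniformly in $X$.

For fixed $j$ and any set $\mathcal E$, Hölder's inequality also gives
$$\langle|T_jAB|1_{\mathcal E}\rangle\le\Big\langle T_j^2\prod_{i\ge j}a_i^2\Big\rangle^{1/2}\Big\langle B^2\prod_{i<j}a_i^4\Big\rangle^{1/4}\langle B^21_{\mathcal E}\rangle^{1/4}\ll_j\mathcal M\,\nu(\mathcal E)^{1/4}.$$
Use this for bounded $j$, and (6.2) for the remaining $j$. For every $\varepsilon>0$ we get
$$\langle|L_dAB|1_{\mathcal E}\rangle\le\big(\varepsilon+C_\varepsilon\,\nu(\mathcal E)^{1/4}\big)\mathcal M.\tag{6.3}$$

For a small constant $c>0$, let
$$\mathcal S=\{d:\ |L_dA|>c\,\mathcal L^{r-1/2}|B|\}.$$
The complement of $\mathcal S$ contributes at most $c\,\mathcal L^{r-1/2}\langle B^2\rangle\ll c\,\mathcal M$ to (6.1). If $c$ is small enough, then $\langle|L_dAB|1_{\mathcal S}\rangle\gg\mathcal M$. By (6.3), there is a constant $c'>0$ such that, for all large $X$,
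$$\nu(\mathcal S)\ge c'.\tag{6.4}$$

### 6.3. Proof of Theorem A, part 1

Take $r=1$ and $k=0$. By Lemma 5, (4.2) and (4.4), we have $\langle B^4\rangle\ll1$. Cauchy–Schwarz and (6.4) give
$$\langle1_{\mathcal S}\rangle\ge\frac{\nu(\mathcal S)^2}{\langle B^4\rangle}\gg1.$$
Since $L_d\ne0$ on $\mathcal S$, part 1 follows. ∎

### 6.4. The lower bound in Theorem B

Let $k>0$ with $\delta_k>0$. From $x^2\le v^2(e^{x/v}+e^{-x/v})$, together with (4.1) and (4.4), we get
$$\int P_j^2\,d\nu\ll v_j^2.$$
By Chebyshev's inequality, the set where $|P_j|>\max(v_j^2,\tau)$ for some $j$ has $\nu$-measure
$$\ll\sum_j\min(j^{-6},\,j^6\tau^{-2}).$$
Fix $\tau$ so large that this measure is at most $c'/2$. Remove this set from $\mathcal S$, and call the rest $\mathcal S'$.

Let $d\in\mathcal S'$. If $v_j^2\ge\tau$, then Lemma 5(1) gives
$$|a_j|^k|b_j|^{2-k}\le(1+e^{-v_j})^2,$$
because $k(k/2-1)+(2-k)k/2=0$. There are only boundedly many other $j$, and for them $a_j$ and $b_j$ are bounded. Hence $|A|^k|B|^{2-k}\ll1$ on $\mathcal S'$. Also $A\neq0$ there, so
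$$|L_d|^k\gg\mathcal L^{k(r-1/2)}|B/A|^k\gg\mathcal L^{k(r-1/2)}B^2.$$
Therefore
$$\langle|L_d|^k\rangle\gg\mathcal L^{k(r-1/2)+k^2/2}\,\nu(\mathcal S')\gg\mathcal L^{kr+k(k-1)/2}.$$
This completes the proof of Theorem B. ∎

### 6.5. Proof of Theorem A, part 2

Let $r=0$, and let $\mathcal N$ be the number of $d\in\mathcal F(X)$ with $L_d\ne0$. For $2-\sqrt2<k<k'\le1$, Hölder's inequality gives
$$\sum_{d\in\mathcal F(X)}L_d^k\le\mathcal N^{1-k/k'}\Big(\sum_{d\in\mathcal F(X)}L_d^{k'}\Big)^{k/k'}.$$
By Theorem B, $\mathcal N\gg X(\log X)^{-kk'/2}$. Take $k$ and $k'$ close to $2-\sqrt2$, and note that $(2-\sqrt2)^2/2=3-2\sqrt2$. ∎
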